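# Approximation of the Hadwiger Number and Related Minor Problems: Polynomial Lower Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for some constant $\varepsilon>0$, the Hadwiger number of an $n$-vertex graph has no polynomial-time $n^{\varepsilon}$-approximation, unless 3-SAT with $N$ clauses can be solved in time $2^{O(N/\log^cN)}$ for every constant $c$. An $O(\sqrt n)$-approximation is known, so under this hypothesis the best ratio is $n^{\Theta(1)}$. The previous lower bound excluded only approximation schemes. Polynomial hardness also follows for the maximum density of a minor or of a shallow minor. Assuming only that NP has no randomized quasi-polynomial algorithms, we exclude the ratio $2^{\log^{1-\varepsilon}n}$ for finding a largest clique minor.

## 1 Introduction

The *Hadwiger number* $h(G)$ is the order of a largest complete minor of $G$. Computing it is NP-hard [9]. Fomin, Lokshtanov, Mihajlin, Saurabh and Zehavi [10] proved that an exact algorithm with running time $n^{o(n)}$ would refute the Exponential Time Hypothesis (ETH).

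Much less is known about approximation. Alon, Lingas and Wahlen [1] achieve the ratio $O(\sqrt n)$. The strongest published lower bound that we know of is due to Wahlen [21]: there is no approximation scheme unless P = NP. Eppstein [9] drew attention to this gap. We close it up to the constant in the exponent.

ETH itself has recently been refuted [17], and 3-SAT on $N$ variables can be solved in time $2^{O(N/\sqrt{\log N})}$ (see [13, Theorem 2.2]). Lower bounds are therefore now based on weaker hypotheses, as in [12]. By *Almost ETH* we mean the following statement: there is a constant $c$ such that no deterministic algorithm solves 3-SAT with $N$ clauses in time $2^{O(N/\log^cN)}$.

**Theorem 1.** *For every constant $c$ there are $\varepsilon>0$ and a deterministic algorithm that, given a 3-CNF formula with $N$ clauses, computes in time $2^{O(N/\log^cN)}$ a graph $G$ and a number $h$ such that*

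- *$h(G)\ge h$ if the formula is satisfiable, and*
- *$h(G)<h/|V(G)|^{\varepsilon}$ otherwise.*

*Hence, unless Almost ETH fails, there is $\varepsilon>0$ such that the Hadwiger number has no polynomial-time $n^\varepsilon$-approximation.*

The exponent is very small, and the reduction is too slow to give NP-hardness. For comparison, the lower bounds for Densest $k$-Subgraph [15] and for undirected Node-Disjoint Paths [4] stop at ratios of the form $n^{1/(\log\log n)^{O(1)}}$. Ratios of that kind hold for clique minors under much weaker assumptions.

**Theorem 2.** *Let $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{RTIME}(n^{\operatorname{polylog}n})$, no polynomial-time algorithm finds a clique minor of order at least $h(G)/2^{\log^{1-\varepsilon}n}$. Unless $\mathrm{NP}\subseteq\mathrm{RTIME}(2^{n^\delta})$ for every $\delta>0$, the same holds for a ratio $n^{\Omega(1/(\log\log n)^2)}$.*

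Appendix C proves Theorem 2 and extends Theorem 1 to dense minors and shallow minors.

**Technical Details.** The chain of reductions is

$$\text{3-SAT}\ \to\ \text{Patch Testing}\ \to\ \text{Rooted Contact}\ \to\ \text{Hadwiger Number}.$$

As in [10] and in the work of Cygan et al. [5], we exploit the fact that a bijection between two sets of size $n$ carries about $n\log n$ bits. We also borrow their device of enumerating all multiplicity vectors and leaving only the bijection to be found. Here the bijection acts on the coordinates of an exponentially large graph, which is what produces a polynomial gap.

In Patch Testing, a table must look like a product of $n$ small *patches* on each of many test sets. A patch is a low-degree polynomial restricted to a surface through prescribed query points, in the style of algebraic PCPs [2]. The soundness proof conditions on a few coordinates, as in direct product testing [7]. There are at most $n$ different patches, so there are at most $4^n$ products up to reordering.

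We represent each such product by a bipartite graph. A rigidity lemma shows that an embedding which preserves even a polynomially small fraction of its edges essentially permutes the $n$ factors. Its proof conditions on noisy observations, as in the pinning lemma and stochastic localization (see [8]). It uses a discrete form of the relation between second derivatives of mutual information and posterior covariances [18].

Finally, we glue many copies of the resulting instance along their terminals. Unwanted adjacencies fall repeatedly on the same few pairs of vertices, while wanted ones are spread out. Only the wanted ones can then contribute to a large clique minor.

**Preliminaries.** Notation and the quoted theorems (P1)–(P6) are in Appendix A. Throughout, $N$ is sufficiently large.

## 2 Lower Bound: Patch Testing

Let $\mathcal X$ be a finite set of *points*, let $\mathcal Y$ be a finite set of *values*, and put $\mathcal A=\mathcal X\times\mathcal Y$. A word in $\mathcal A^n$ has a *point part* in $\mathcal X^n$ and a *value part* in $\mathcal Y^n$.

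A *patch* is a subset of $\mathcal A$ that is the graph of a function on exactly $M$ points. A *box* is a product of $n$ subsets of $\mathcal X$, each of size $M$. A *table* is a function $f:\mathcal X^n\to\mathcal Y^n$, and $\hat f(x)$ is the word with point part $x$ and value part $f(x)$.

> **Patch Testing$(\delta,\lambda,\gamma)$**
>
> **Input:** A family $\mathcal T$ of at most $n$ patches, and sets $U_s\subseteq\mathcal X^n$ for $s\in\mathcal S$, each a union of at most $M^{\lambda n}$ boxes.
>
> **Yes:** There is a table $f$ such that every $s$ admits $T_1,\dots,T_n\in\mathcal T$ with $T_1\times\dots\times T_n\subseteq\hat f(U_s)$.
>
> **No:** Every table $f$ satisfies $\mathbb E_{s\in\mathcal S}\operatorname{score}(f,s)\le M^{-\gamma n}$.

Here

$$\operatorname{score}(f,s)=M^{-n}\max_{T_1,\dots,T_n\in\mathcal T}\big|\{x\in U_s:\ \hat f(x)_v\notin T_v\text{ for at most }\delta n\text{ indices }v\}\big|.$$

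This section proves the following lemma.

**Lemma 3.** *There is an absolute constant $\delta>0$ such that for all $c,\lambda>0$ there are $\gamma>0$ and a reduction from 3-SAT with $N$ clauses to Patch Testing$(\delta,\lambda,\gamma)$. It runs in time $M^{O(n)}$, and*

$$\sqrt N\le n\le N/\log^{c+1}N,\qquad \log^3N\le M\le|\mathcal A|\le\log^{O(1)}N.\tag{1}$$

### Construction

Apply (P1), whose constants are $c_0$ and $C_0$, and put $\delta=c_0/(50C_0)$. Choose further constants in this order: a large integer $k$, a large integer $\ell$, a small $\sigma>0$, a large integer $r$, and a small $\gamma>0$.

Let $d$ be a power of two with $d=\Theta(\log^{1/5}N)$. Put $q=d^\ell$, $\mathbb F=\mathbb F_q$, $K=d^k$ and $D=2kd$. Let $\mathbb K\subseteq\mathbb F^k$ be the $k$-th power of a $d$-element subset of $\mathbb F$.

After adding fewer than $K$ clauses on new variables, split the clauses into $n$ groups of size $K/4$. (We let $c_0$ absorb the negligible loss in the gap.) Split the variables into $n$ groups of size at most $K$, and give the variables of each group distinct *positions* in $\mathbb K$.

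In clause group $v$, give the literal occurrences distinct *slots* in $\mathbb K$, leaving a fixed slot $o$ unused. Let $u(v,i)$ be the variable group of the literal in slot $i$, and put $u(v,o)=v$.

A *seed* $s$ consists of the following independent choices for each $v\in[n]$:

- $d$ pairwise independent uniform clauses of group $v$, generated from $O(\log K)$ bits;
- a *key* $(w_v,\beta_v)\in\mathbb F^k\times\mathbb F$;
- polynomial maps $A_v,B_v:\mathbb F\to\mathbb F^{2k}$ and $E_v:\mathbb F\to\mathbb F$ of degree less than $r$.

Identify $[d]$ with $\mathbb F_2^{\log_2d}$ and fix an $\mathbb F_2$-linear surjection $\chi:\mathbb F\to[d]$. An *answer* is a vector $a\in[d]^n$. Greedily choose an encoding $a\mapsto\tilde a\in[d^2]^n$ of minimum distance at least $n/3$.

A polynomial $P$ on $\mathbb F^{2k}=\mathbb F^k\times\mathbb F^k$ *passes the check* $F_v(s,a)$ if both of the following hold.

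1. For each sampled clause of group $v$, the three values $P(\text{slot},\text{position})$ of its variables lie in $\{0,1\}$ and satisfy it.
2. For $i=o$ and for each slot $i$ of a sampled clause, $\chi(\beta_uP(i,w_u))=a_u$, where $u=u(v,i)$.

The check queries $j\le6d+1$ distinct points, which do not depend on $a$. Fix distinct $e_1,\dots,e_{6d+1}\in\mathbb F$. Let $\Psi_v$ be the curve of degree less than $j$ that visits the query points at $e_1,\dots,e_j$. Define the *surface*

$$\Phi_v(\omega,\omega')=\Psi_v(\omega)+A_v(\omega)\prod_{i\le j}(\omega-e_i)+\omega'B_v(\omega).$$

The images of two distinct arguments either are distinct query points or have a uniformly distributed difference. So $\Phi_v$ is injective with probability at least $1-q^{4-2k}$. Let $\mathcal S$ be the set of seeds for which all $\Phi_v$ are injective. It contains at least a $2^{-n}$ fraction of all seeds.

Encode the check $F_v(s,a)$ (as a list of points and conditions), the surface $\Phi_v$ and the symbol $\tilde a_v$ injectively as a univariate polynomial $g_v$ of degree $O(d)$. The *tag* is the polynomial $\tau_v(\omega)=\omega^rg_v(\omega)+E_v(\omega)$. Put $\mathcal X=\mathbb F^{2k}\times\mathbb F^2$, $\mathcal Y=\mathbb F$, $M=q^3$, and

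$$C_v(s,a)=\Phi_v(\mathbb F^2)\times\operatorname{graph}(\tau_v),\qquad U_s=\bigcup_a\prod_vC_v(s,a).$$

The number of boxes in $U_s$ is at most $d^n\le M^{\lambda n}$. For all $s\in\mathcal S$, $a$ and $v$, and every $P$ of degree at most $D$ that passes $F_v(s,a)$, put into $\mathcal T$ the function $(p,\cdot)\mapsto P(p)$ on $C_v(s,a)$.

The domain of a patch determines its tag, and hence its check, its surface and $\tilde a_v$. Different domains have different tags, so they share $O(dq^2)$ points. A patch is determined by its tag and by the bivariate polynomial $P\circ\Phi_v$, of degree $O(d^2)$. Thus $|\mathcal T|\le q^{O(d^4)}\le n$. The bounds (1) hold for large $k$ and $\ell$, and exhaustive enumeration builds the instance in time $M^{O(n)}$.

### Completeness

Given a satisfying assignment, let $z_u$ be a polynomial of individual degrees less than $d$ that interpolates it on variable group $u$. Interpolation in the first $k$ variables gives polynomials $P_v$ of degree at most $D$ with $P_v(i,\cdot)=z_{u(v,i)}$ for all slots $i$ in use and for $i=o$.

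Let $f(x)_v$ be the value of $P_v$ at the first component of $x_v$. For every seed, the answer $a_u=\chi(\beta_uz_u(w_u))$ makes each $P_v$ pass its check. So we have a Yes-instance.

### Soundness

Assume that the formula is unsatisfiable. In the rest of this section, implicit constants depend only on $k$.

**Claim 4.** *Fix polynomials $Q_1,\dots,Q_n$ of degree at most $D$. At most a $d^{-\delta n/2}$ fraction of all seeds admit an answer for which at least $(1-4\delta)n$ of the $Q_v$ pass their checks.*

*Proof.* Read an assignment from the polynomials $Q_u(o,\cdot)$, treating non-Boolean values as $0$. Fix the set $I$ of indices that pass. Call $u\in I$ *disputed* if some $v\in I$ samples a clause with a slot $i$ such that $u(v,i)=u$ and $Q_v(i,\cdot)\ne Q_u(o,\cdot)$. This does not depend on the keys.

For a disputed $u$, passing requires $\chi(\beta_u(Q_v(i,w_u)-Q_u(o,w_u)))=0$. This has probability at most $D/q+1/d\le2/d$, independently over $u$. So the case of at least $\delta n$ disputed indices contributes at most $(2/d)^{\delta n}$.

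Otherwise, fix the set of disputed indices. Call a violated clause *exposed* if its group is in $I$ and all its variables belong to undisputed groups in $I$. No exposed clause can have been sampled. The fraction of exposed clauses is at least $c_0-4\delta-20C_0\delta\ge c_0/2$. Hence in at least $c_0n/4$ groups this fraction is at least $c_0/4$. By Chebyshev's inequality, the sample of such a group misses all exposed clauses with probability at most $4/(c_0d)$.

The total probability is at most $2^n(2/d)^{\delta n}+4^n(4/(c_0d))^{c_0n/4}\le d^{-\delta n/2}$. ∎

Suppose that a table $f$ has average score above $M^{-\gamma n}$. We contradict Claim 4 in three steps. Entropies and divergences are taken in base $q$.

**Step 1: one box per seed.** For each $s$, fix patches $T_v(s)$ that attain the score. Consider the answers $a$ for which $C_v(s,a)$ differs from the domain of $T_v(s)$ for at least $2\delta n$ indices. Together their boxes contribute at most $d^n2^n(O(d)/q)^{\delta n}\le q^{-\delta n/2}$ to the score. By the distance of the encoding $\tilde a$, at most one answer $a(s)$ remains.

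Parametrize the points $x$ of its box by $\boldsymbol\omega=(\omega_v,\omega_v',\omega_v'')_v\in\mathbb F^{3n}$, writing

$$p_v=\Phi_v(\omega_v,\omega_v'),\qquad x_v=(p_v,\omega_v'',\tau_v(\omega_v'')),\qquad y_v=f(x)_v.$$

By pigeonhole, there are a set $I\subseteq[n]$ with $|I|\ge(1-3\delta)n$, and a set of pairs $(s,\boldsymbol\omega)$ of density at least $q^{-4\gamma n}$ among all pairs, on which

$$y_v=P_v^s(p_v)\quad\text{for all }v\in I.\tag{2}$$

Here $P_v^s$ is a polynomial that defines $T_v(s)$ and passes $F_v(s,a(s))$. (Set $P^s_v=0$ for seeds that do not occur.) From now on $(s,\boldsymbol\omega)$ is uniform on this set. Its divergence from the uniform law on all pairs is at most $4\gamma n$.

**Step 2: $y_v$ is nearly determined by $p_v$.** We claim that

$$H(y_S\mid p_S)\le\sigma^2n\quad\text{for every }S\subseteq I.\tag{3}$$

Write $x=(p_S,x^*)$, and let $\mu$ be the number of field elements in $x^*$. Keep $s$ and $(\omega_v,\omega'_v)_{v\in S}$, and draw the remaining parameters $r$ times, conditionally independently. This gives $x_1^*,\dots,x_r^*$, and by (2) all draws have the same $y_S$. By the chain rule, the seed and all parameters together have divergence at most $4r\gamma n$ from uniform.

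Consider the at most $2rn$ evaluations of surfaces and tags that occur in $x_1^*,\dots,x_r^*$. Call one *stale* if its first argument is some $e_i$, or equals that of an earlier evaluation of the same surface or tag. Under the uniform law, each evaluation is stale with conditional probability at most $q^{-1/2}$. By (P3), the expected number of stale evaluations under our law is $O(r\gamma n)$.

Obtain $\tilde x$ from $(x_1^*,\dots,x_r^*)$ by replacing the outputs of stale evaluations by independent uniform field elements. For a fixed answer and under the uniform law, $\tilde x$ is uniform and independent of $p_S$, because the values of $A_v$ and $E_v$ are $r$-wise independent. Conditioning on $a(s)$ raises the average divergence by at most $n$. Data processing therefore gives $H(\tilde x\mid p_S)\ge r\mu-4r\gamma n-n$. The replacements and their locations have entropy $O(r\gamma n)$, so

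$$H(x_1^*,\dots,x_r^*\mid p_S)\ge r\mu-n-O(r\gamma n).$$

On the other hand, $f$ determines $y_S$ from $p_S$ and any single $x_i^*$. Hence the left side is at most $H(y_S\mid p_S)+r(\mu-H(y_S\mid p_S))$. Thus $H(y_S\mid p_S)=O(\gamma+1/r)n$, which proves (3).

We have $\sum_{v\in S}H(y_v\mid p_S,y_{S\setminus v})\le H(y_S\mid p_S)$. Averaging over the sets $S\subseteq I$ of size $\lceil\sigma n\rceil$ gives a set $S_0$ of size less than $\sigma n$ such that $V=(p_{S_0},y_{S_0})$ satisfies

$$\sum_{v\in I}H(y_v\mid p_v,V)\le\sigma n.$$

The variable $V$ takes $q^{O(\sigma n)}$ values. Put $L=q^{\sqrt\sigma}$ and, given $V$, define

$$\mathcal L_v=\{(p,y):\ \Pr[y_v=y\mid p_v=p,V]\ge1/L\}.$$

This set has at most $L$ elements above each $p$. By Markov's inequality, the expected number of $v\in I$ with $(p_v,y_v)\notin\mathcal L_v$ is at most $\sqrt\sigma n$.

**Step 3: decoding.** Let $C_1$ be the constant of (P2). Let $\mathcal Q_v$ be the set of polynomials of degree at most $D$ whose graphs contain at least $\frac12L^{-3C_1}q^{2k}$ elements of $\mathcal L_v$. Two such graphs share at most $Dq^{2k-1}$ elements, so inclusion–exclusion gives $|\mathcal Q_v|\le L^{O(1)}$. Let $\mathcal L_v'$ be $\mathcal L_v$ with these graphs removed.

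Call a line in $\mathbb F^{2k}$ *rich* if the graph of some polynomial of degree at most $D$ on it contains at least $q/L$ elements of $\mathcal L_v'$. At most a $1/L$ fraction of lines are rich.

Indeed, suppose otherwise, and split $\mathcal L_v'$ into at most $L$ partial functions. One of them has average agreement at least $L^{-3}$ with polynomials on lines. Extend it to a total function so that no polynomial of degree at most $D$ agrees with more than $2q^{2k-1}$ of the new values. A random extension works, since $q^{(D+1)^{2k}}e^{-q^{2k-1}/3}<1$. Now (P2) gives a polynomial whose graph contains at least $(L^{-3C_1}-2/q)q^{2k}$ elements of $\mathcal L_v'$. It belongs to $\mathcal Q_v$, a contradiction.

For $v\in I$, consider three events.

- (a) $\omega_v$ is some $e_i$, or $B_v(\omega_v)=0$, or the line $\Phi_v(\omega_v,\cdot)$ is rich.
- (b) Event (a) fails, and $(p_v,P_v^s(p_v))\in\mathcal L_v'$.
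- (c) Some $Q\in\mathcal Q_v$ satisfies $Q(p_v)=P_v^s(p_v)$ but $Q\circ\Phi_v\ne P_v^s\circ\Phi_v$.

Fix the lists and use the uniform law on $(s,\boldsymbol\omega)$. The events of each type have conditional probability at most $2/L$ and are conditionally independent over $v$. For (a), condition on the sampled clauses and the keys. For (b), condition on $s$ and all $\omega_v$. For (c), condition on $s$ and use the Schwartz–Zippel bound $|\mathcal Q_v|\cdot O(d^2)/q$.

Given $V$, our law has average divergence $O(\sigma n)$ from uniform. By (P3), the expected number of these events is $O(\sqrt\sigma n)$.

Hence, with probability at least $1/2$, all but at most $\delta n$ indices $v\in I$ have a polynomial $Q_v\in\mathcal Q_v$ that agrees with $P_v^s$ on the whole surface. Such a $Q_v$ passes $F_v(s,a(s))$. Set $Q_v=0$ for the other indices. Over all values of $V$, there are $q^{O(\sqrt\sigma n)}$ possible tuples $(Q_v)_v$. Claim 4 yields

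$$\tfrac12q^{-4\gamma n}\le q^{O(\sqrt\sigma n)}\,q^{-\delta n/(2\ell)}.$$

This is false for small $\sigma$ and $\gamma$, which proves Lemma 3. ∎

## 3 Lower Bound for the Rooted Contact Problem

A *conflict* of two vectors over $\{0,\pm1\}$ is a coordinate in which their product is $-1$. A *rooted model* in a graph with terminals is a family of disjoint connected vertex sets $B_w\ni w$, one for each terminal $w$. We say that $w$ *owns* the vertices of $B_w$.

> **Rooted Contact**
>
> **Input:** A graph $\Gamma$ with left and right terminals, and a threshold $j$. Left terminals have labels in $\{\pm1\}^d$. Right terminals have labels in $\{0,\pm1\}^d$, all with the same number $t^*$ of nonzero entries.
>
> **Task:** Over all rooted models, maximize the number of pairs $(w,w')$, with $w$ left and $w'$ right, such that $B_w$ is adjacent to $B_{w'}$ and the labels have at most $j$ conflicts.

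We denote the optimum by $\operatorname{val}_j(\Gamma)$. The goal of this section is the following lemma.

**Lemma 5.** *For every $c$ there are $\zeta>0$ and an algorithm that maps a formula with $N$ clauses, in time $2^{O(d)}$, to an instance $(\Gamma,j)$ with $0\le j\le t^*$ and a number $\Lambda\ge2^{\zeta d}$. Here $\sqrt N\le d=O(N/\log^cN)$. If the formula is satisfiable, then $\operatorname{val}_j(\Gamma)\ge\Lambda$. Otherwise $\operatorname{val}_{j+\zeta d}(\Gamma)\le2^{-\zeta d}\Lambda$.*

The main tool is the rigidity lemma, proved in Appendix B. Given an injection $\mathcal A\to\{\pm1\}^b$, we regard words in $\mathcal A^n$ as vectors in $\{\pm1\}^m$, where $m=nb$. Given $t$ and $j$, a *probe* is a vector in $\{0,\pm1\}^m$ with exactly $t$ nonzero entries. For each word, the number of probes that have exactly $j$ conflicts with it is $\Delta=\binom mt\binom tj$.

**Lemma 6 (Rigidity).** *For every $\delta>0$ there is $\lambda>0$ with the following property. Fix $\gamma>0$ and the constants in (1). Then there is a constant $\eta>0$ such that, given a family $\mathcal T$ of at most $n$ patches, one can compute in time $2^{\operatorname{polylog}N}$ an injection $\mathcal A\to\{\pm1\}^b$ with $b=\Theta(\log M)$, and integers $t\le m$ and $j\in[t/4,t/2]$, for which the following holds.*

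*Let $Z$ be a finite random variable that determines words $X,Y\in\mathcal A^n$, and let $\psi$ be a map from probes to probes. Suppose that:*

- *(R1) $X$ lies in a fixed product $T_1\times\dots\times T_n$ of patches from $\mathcal T$, and takes no value with probability above $e^{\eta m}M^{-n}$;*
- *(R2) for every $J\subseteq[n]$, the subword $Y_J$ takes no value with probability above $M^{2\lambda n-|J|}$;*
- *(R3) for every value of $Z$, there are at least $e^{-\eta m}\Delta$ probes that have exactly $j$ conflicts with $X$, and whose images under $\psi$ are distinct and have at most $j+\eta m$ conflicts with $Y$.*

*Then there is a map $\pi:[n]\to[n]$ such that, with probability at least $M^{-\gamma n/2}$, we have $Y_v=X_{\pi(v)}$ for all but at most $\delta n$ indices $v$.*

*Proof of Lemma 5.* Take $\delta$ from Lemma 3 and $\lambda$ from Lemma 6. Apply Lemma 3, and then Lemma 6. Decrease $\eta$ so that $\eta\le1$ and $e^{\eta m}\le M^{\min(\lambda,\gamma/8)n}$, and put $\eta'=\eta/10$. Note that $n=o(m)$.

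**Construction.** Order $\mathcal T$, and let $\mathcal P$ be the set of products of $n$ patches listed in nondecreasing order. Then $|\mathcal P|\le4^n$.

Put $L=128m$, and greedily choose a code $\operatorname{enc}:\mathcal X^n\to\{\pm1\}^L$ of distance at least $L/4$. A *name* of $x\in\mathcal X^n$ is a vector $\nu\in\{\pm1\}^{2L}$ with $\nu_l\nu_{L+l}=\operatorname{enc}(x)_l$ for all $l$. A *window* is a vector in $\{0,\pm1\}^{2L}$ that is nonzero in exactly one of the coordinates $l$ and $L+l$, for every $l$. There are $4^L$ windows. For each $x$ and each window $\omega$, exactly one name $\nu(x,\omega)$ of $x$ has no conflict with $\omega$.

Let $R=2^{Cm}$ for a large constant $C$. The graph $\Gamma$ is built as follows.

- For each $x$, each name $\nu$ of $x$ and each $i\in[R]$, create a *selector* $(\nu,i)$. For every word $Y$ with point part $x$, attach to this selector a pendant left terminal with label $(Y,\nu)$.
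- For each $s\in\mathcal S$, $T\in\mathcal P$ and window $\omega$, create a *board* with the following vertices and edges.
  - It has a *left site* $(X,i)$ for all $X\in T$ and $i\in[R]$. This site is adjacent to the selectors $(\nu(x,\omega),i)$ with $x\in U_s$.
  - For each probe $g$ and each $i'\in[R^2]$, it has a *right site* $(g,i')$ and a right terminal with label $(g,\omega)$ and index $i'$. Each right terminal is adjacent to all right sites of the board with the same index.
  - A *main edge* joins $(X,i)$ to $(g,i')$ whenever $X$ and $g$ have exactly $j$ conflicts.

The labels have length $d=257m$, and the construction takes time $2^{O(m)}$. Put $\Lambda=|\mathcal S|\,4^LR^3M^n\Delta$ and $\zeta=\eta'/257$.

**Completeness.** Let $f$ be a table that witnesses a Yes-instance. Give each selector of $x$ to its pendant terminal with word $\hat f(x)$. For each $s$, choose $T\in\mathcal P$ and a permutation $\Pi$ of the $n$ blocks such that $\Pi T\subseteq\hat f(U_s)$.

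In every board $(s,T,\omega)$, give the site $(X,i)$ to the owner of $(\nu(x,\omega),i)$, where $\hat f(x)=\Pi X$. Give the site $(g,i')$ to the right terminal with probe $\Pi g$ and index $i'$. The main edges of these boards yield $\Lambda$ distinct pairs, each with exactly $j$ conflicts.

**Soundness.** Suppose that a rooted model has more than $e^{-\eta'm}\Lambda$ adjacent pairs $(w,w')$ with at most $j+\eta'm$ conflicts. We show that the Patch Testing instance is not a No-instance. We begin by discarding two kinds of pairs.

First, discard a pair if $w'$ owns a selector or a left site, or if $B_w$ and $B_{w'}$ are joined by an edge that is not a main edge. There are $R\,2^{O(m)}$ selectors, left sites and left terminals, and $R^22^{O(m)}$ non-main edges, with constants independent of $C$. So this discards at most $R^22^{O(m)}\le e^{-m}\Lambda$ pairs.

Second, let $\omega$ be the window of $w'$. Discard the pair if $w$ owns a selector $(\nu(x,\omega),i)$ such that $x$ is not the point part of the word of $w$. To count these pairs, fix the selector, which fixes $w$. For at least $L/4$ indices $l$, the names of the selector and of $w$ differ in exactly one of the coordinates $l$ and $L+l$.

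There are $2^L$ windows without conflict with the selector's name. By Hoeffding's inequality, at most an $e^{-L/32}$ fraction of them have at most $L/16$ conflicts with the name of $w$. Only these windows matter, since $j+\eta'm\le L/16$. There are at most $2^{m+L}R$ selectors, and each window occurs in at most $|\mathcal S|\,2^m3^mR^2$ right terminals. So this discards at most $12^me^{-4m}\Lambda\le e^{-m}\Lambda$ pairs.

Group the remaining pairs by the board and the index $i'$ of $w'$. For each of them, $B_{w'}$ consists of $w'$ and right sites of that board and index. Charge the pair to a main edge between $B_w$ and $B_{w'}$. No edge is charged twice, so a group has at most $RM^n\Delta$ pairs.

Call a group *heavy* if it has at least $e^{-2\eta'm}RM^n\Delta$ pairs. Since $|\mathcal P|=e^{o(m)}$, at least an $e^{-2\eta'm}$ fraction of all $(s,\omega)$ have a heavy group.

Fix a heavy group, in a board $(s,T,\omega)$ and with index $i'$. At least $\frac12e^{-2\eta'm}RM^n$ left sites each have at least $\frac12e^{-2\eta'm}\Delta$ edges charged by this group. As $t/4\le j\le t/2$, a left terminal occurs in at most $(t+1)3^{\eta'm}\Delta$ pairs of the group. It therefore owns at most $e^{4\eta'm}$ of these sites. Keep one site per owner. At least $e^{-\eta m}RM^n$ sites remain.

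Let $Z=(X,i)$ be a uniformly random remaining site, and let $Y$ be the word of its owner. Let $\psi(g)$ be the probe of the owner of $(g,i')$ if that owner is a right terminal, and arbitrary otherwise. Then (R1) holds, and the charged edges at $Z$ give (R3).

The board is attached to the rest of $\Gamma$ only through the selectors $(\nu(x,\omega),i'')$ with $x\in U_s$. So the owner of $Z$ owns such a selector. By the second discarding rule, $x$ is the point part of $Y$. Different values of $Z$ give different selectors, and at most $RM^{\lambda n+n-|J|}$ of these selectors have a prescribed $x_J$. This proves (R2).

Define $f_{\omega,i}(x)$ to be the value part of the word of the left terminal that owns $(\nu(x,\omega),i)$, and define it arbitrarily if there is none. These tables do not depend on $s$. Apply Lemma 6, and use the patches $T_{\pi(1)},\dots,T_{\pi(n)}$, where $T=\prod_uT_u$. We obtain

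$$\frac1R\sum_{i\in[R]}\operatorname{score}(f_{\omega,i},s)\ge e^{-\eta m}M^{-\gamma n/2}$$

for every $(s,\omega)$ that has a heavy group. Averaging over $s$ and $\omega$, some table has average score at least $e^{-2\eta m}M^{-\gamma n/2}>M^{-\gamma n}$, as required. ∎

## 4 Lower Bound: Hadwiger Number

It remains to remove the terminals and their labels.

**Lemma 7.** *Fix $\zeta\in(0,1]$. Given an instance of Rooted Contact with $|\Gamma|\le2^{O(d)}$ and an integer threshold $0\le j\le t^*$, one can compute in time $2^{O(d)}$ a graph $G$ and an integer $B$ such that*

$$\Omega\Big(\sqrt{B\operatorname{val}_j(\Gamma)/d}\Big)\le h(G)\le O\Big(\sqrt{B(\operatorname{val}_{j+\zeta d}(\Gamma)+1)}\Big).$$

*Proof.* Take a ground set of $10d$ elements. It consists of the pairs $(l,\pm1)$ for $l\in[d]$, and of three sets $P_0,P_L,P_R$ of sizes $4d,2d,2d$. For a terminal $w$ with label $z$, put

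$$S_w=\begin{cases}P_0\cup P_L\cup\{(l,-z_l):l\in[d]\}&\text{if $w$ is left,}\\ P_0\cup P_R\cup\{(l,z_l):z_l\ne0\}&\text{if $w$ is right.}\end{cases}$$

Each $S_w$ has at least $6d$ elements. For terminals on the same side, $|S_w\cup S_{w'}|\le8d$. For terminals on opposite sides with $j'$ conflicts, $|S_w\cup S_{w'}|=9d+t^*-j'$.

Let $u=9d+t^*-j$, so that $9d\le u\le10d$. Let $\Sigma$ be an alphabet whose size is a constant power of two with $|\Sigma|^{\zeta d}\ge|\Gamma|^2$. Put $B=|\Sigma|^u$.

For a power of two $h\le B$, define the following random graph. Choose pairwise independent uniform strings $\xi_1,\dots,\xi_B\in\Sigma^{10d}$, and take $B$ disjoint copies of $\Gamma$. In copy $i$, give terminal $w$ the *address* $(w,\xi_i|_{S_w})$. Identify terminals with equal addresses, and call the result $G^*$.

Next, map left addresses to $h$ *hubs* and right addresses to $h$ other hubs, using two independently chosen pairwise independent hash functions. Identify each address with its hub, and delete loops and parallel edges.

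This uses $O(d)$ random bits. Let $G$ be the disjoint union of the resulting graphs over all $h$ and all choices of these bits.

**Lower bound.** Fix an optimal rooted model, with $\Lambda=\operatorname{val}_j(\Gamma)\ge1$ pairs, and use it in every copy. Take $h$ with $\sqrt{B\Lambda}\le h<2\sqrt{B\Lambda}$. Then $h\ge\Lambda|\Sigma|^{4d}$, because $\sqrt\Lambda\le|\Sigma|^{d/2}$.

There are $B\Lambda$ triples $(i,w,w')$ consisting of a copy and a counted pair. Fix one. In expectation, at most $1+B|\Sigma|^{-u}=2$ triples have the same two addresses. At most $\Lambda(1+B|\Sigma|^{-6d})\le2h$ have the same left address, and the same bound holds on the right. So the expected number of triples with the same two hubs is at most $2+2+2+B\Lambda/h^2\le7$.

By Cauchy–Schwarz, some outcome has at least $B\Lambda/7\ge h^2/28$ distinct pairs of hubs among its triples. Contracting every set of the model into its hub gives a minor with at most $2h$ vertices and at least $h^2/28$ edges. Now (P6) gives $h(G)=\Omega(h/\sqrt d)$.

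**Upper bound.** Consider the branch sets of a clique minor in one of the graphs. A branch set without a hub lies among the non-terminals of one copy. Such sets are pairwise adjacent, so they lie in the same copy, and there are at most $|\Gamma|$ of them.

Pull the other branch sets back to $G^*$. Every component of a preimage contains an address. Using spanning forests, split the preimages into connected parts with exactly one address each. Let every unused address form its own part. The parts induce a rooted model in each copy.

For each two branch sets with hubs, choose two of their parts that are adjacent in some copy $i$. Different pairs of branch sets give different pairs of parts. At most $B\operatorname{val}_{j+\zeta d}(\Gamma)$ of these pairs come from terminals on opposite sides with at most $j+\zeta d$ conflicts.

Any other pair is determined by its terminals $w,w'$ and by the restriction of $\xi_i$ to $S_w\cup S_{w'}$, a set of at most $u-\zeta d$ elements. So there are at most $|\Gamma|^2|\Sigma|^{u-\zeta d}\le B$ other pairs. Hence the number $h'$ of branch sets with hubs satisfies

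$$\binom{h'}2\le B(\operatorname{val}_{j+\zeta d}(\Gamma)+1).$$

Since $|\Gamma|\le\sqrt B$, the bound follows. ∎

*Proof of Theorem 1.* Apply Lemma 5 and then Lemma 7. A satisfiable formula gives $h(G)=\Omega(\sqrt{B\Lambda/d})$. An unsatisfiable one gives $h(G)=O(2^{-\zeta d/2}\sqrt{B\Lambda})$. The ratio between these bounds is $2^{\Omega(d)}$, while the order of $G$ and the running time are $2^{O(d)}$. ∎

## A Preliminaries

We write $|\Gamma|$ for the number of vertices of $\Gamma$. The *branch sets* of a clique minor are disjoint, connected, pairwise adjacent vertex sets. The degree of a polynomial is its total degree unless stated otherwise.

Entropy, mutual information and divergence are denoted by $H$, $I(\cdot\,;\cdot)$ and $\mathrm{KL}$. Outside Section 2 they use natural logarithms. The Euclidean norm is $|\cdot|$. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$.

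**(P1) Short PCPs** ([6], with the standard reduction to bounded occurrence). There are constants $c_0\in(0,1)$ and $C_0\ge1$, and a polynomial-time map from 3-CNF formulas with $N$ clauses to 3-CNF formulas with between $N$ and $N\log^{C_0}N$ clauses in which each variable occurs at most $C_0$ times. Satisfiable formulas remain satisfiable. For an unsatisfiable input, every assignment violates at least a $c_0$ fraction of the output clauses.

**(P2) Low-degree testing** [3, 11]. There is a constant $C_1$ such that the following holds for $D\ge1$, $\epsilon\le1/2$ and $q\ge(D/\epsilon)^{C_1}$. Let $f:\mathbb F_q^{k}\to\mathbb F_q$, and assign to each line a polynomial of degree at most $D$. Suppose that at a random point of a random line, $f$ agrees with the assigned polynomial with probability at least $\epsilon$. Then some polynomial of degree at most $D$ agrees with $f$ on at least an $\epsilon^{C_1}$ fraction of $\mathbb F_q^k$.

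**(P3) Change of measure.** For laws $P,Q$ and a function $\phi$, Jensen's inequality gives the Donsker–Varadhan bound $\mathbb E_P\phi\le\mathrm{KL}(P\|Q)+\ln\mathbb E_Qe^\phi$. In particular, suppose that under $Q$, any $i$ of $l$ given events occur together with probability at most $\beta^i$, for every $i$. Then the expected number that occur under $P$ is at most $(\mathrm{KL}(P\|Q)+l\ln2)/\ln(1/\beta)$.

**(P4) Marton's inequality** [16]. If $Q$ is a product law on sequences of length $t$, then every law $P$ has a coupling with $Q$ of expected Hamming distance at most $\sqrt{t\,\mathrm{KL}(P\|Q)/2}$.

**(P5) The Powers–Størmer inequality** [19]. Positive semidefinite matrices satisfy $\|A^{1/2}-B^{1/2}\|_F^2\le\|A-B\|_1$.

**(P6) Dense graphs have clique minors** [14, 20]. A graph of average degree $a\ge2$ has a clique minor of order $\Omega(a/\sqrt{\log a})$.

## B Details Omitted from Section 3: Proof of Lemma 6

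Choose $\tau>0$ small in terms of $\delta$, with $1/\tau$ an integer, and put $\lambda=\rho=\tau^3$. Let $b=\lceil C\ln|\mathcal A|\rceil$, with $C$ large in terms of $\tau$. Choose $\alpha>0$ small in terms of $\rho$, $\gamma$ and the constant that bounds $b/\ln M$. Then choose $p>0$ small in terms of $\alpha$, and put $\eta=p^2$.

Let $t\in[pm/2,pm]$ be a multiple of $2/\rho$, and put $j=(1-\rho)t/2$. In the estimates below, constants in $O(\cdot)$ are absolute.

### B.1 The encoding

We need a map $\mathcal A\to\{\pm1\}^b$, whose images we call *codewords*, with three properties.

- (E1) Codewords $x,y$ of distinct symbols satisfy $|\langle x,y\rangle|\le\rho b$.
- (E2) If $T\in\mathcal T$ and $S\subseteq[b]$ satisfies $2^{|S|}\le\sqrt M$, then at most $2M2^{-|S|}$ codewords of $T$ have any given restriction to $S$.
- (E3) If $V$ is a $b\times b$ matrix with entries in $b^{-2}\mathbb Z$ and $\|V\|\le2$, then there are no $b^2$ disjoint pairs $(x,y)$ of distinct codewords with $|\langle y,Vx\rangle|\ge\tau b/2$.

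For a uniformly random map, the Hoeffding and Chernoff bounds show that the failure probabilities are at most

$$2|\mathcal A|^2e^{-\rho^2b/2},\qquad n3^be^{-\sqrt M/3},\qquad e^{O(b^2\ln b)}\big(2|\mathcal A|^2e^{-\tau^2b/32}\big)^{b^2}.$$

All three tend to zero. Exhaustive search finds a suitable map in time $2^{\operatorname{polylog}N}$. We record three consequences.

**Fact 8.** *If $\theta^2\ge2\rho$ and $z\ne0$, then at most $2/\theta^2$ codewords $y$ satisfy $|\langle y,z\rangle|\ge\theta\sqrt b\,|z|$.*

Indeed, a suitably signed sum of $l$ such codewords has squared norm at least $l^2\theta^2b$. By (E1), its squared norm is at most $lb+l^2\rho b$.

**Fact 9.** *If $\|V\|\le1$, then $O(b^2/\tau^2)$ pairs of distinct codewords satisfy $|\langle y,Vx\rangle|\ge\tau b$.*

To see this, round the entries of $V$ and apply (E3). A maximal family of disjoint such pairs covers fewer than $2b^2$ codewords. By Fact 8, each of these codewords lies in $O(1/\tau^2)$ pairs.

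**Fact 10.** *Suppose that a random variable $V$ determines lists $\mathcal L_1,\dots,\mathcal L_n$ of at most $b^4$ codewords each. Then*

$$\mathbb E\,|\{v:Y_v\in\mathcal L_v\}|\le3\rho n+I(Z;V)/\ln M,$$

*and the same holds for $X$.*

For fixed lists, summing (R2) over $J$ gives $\mathbb E\,M^{|\{v:Y_v\in\mathcal L_v\}|}\le(2b^4)^nM^{2\rho n}\le M^{3\rho n}$. Apply (P3) to the law of $Z$ given $V$, and average. By (R1), the bound (R2) also holds for $X$.

### B.2 Samples of $X$ simulate samples of $Y$

A *sample* of $X$ consists of a uniform coordinate $a\in[m]$ and a sign that equals the $a$-th bit of $X$ with probability $(1+\rho)/2$. Samples of $Y$ are defined in the same way. All samples are independent given $Z$.

**Claim 11.** *Let $V$ and $W$ be collections of samples, and let $l$ be a multiple of $t$. If $X^{[l]}$ and $Y^{[l]}$ denote $l$ new samples of $X$ and of $Y$, then*

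$$I(V;Y^{[l]}\mid W)\le I(V;X^{[l]}\mid W)+\alpha^6l.$$

*Proof.* Given $Z$, let $g$ be uniform among the probes from (R3), and list its nonzero entries in random order. We have

$$t!\,\Delta\,m^{-t}\Big(\frac{1-\rho}2\Big)^j\Big(\frac{1+\rho}2\Big)^{t-j}\ge\frac{e^{-p^2m}}{t+1},$$

because $j$ is the mode of the relevant binomial law. So the list has divergence $O(p^2m)$ from $t$ samples of $X$. The probe $\psi(g)$ is uniform on a set of the same size, and each additional conflict costs a factor of at most $3$. Hence its randomly ordered list has divergence $O(p^2m)$ from $t$ samples of $Y$.

Using (P4) conditionally on $Z$, couple each list with true samples so that $O(p^{3/2}m)$ entries differ in expectation. Regard probes and sample sequences as count vectors in $\mathbb Z^{2m}$. Let $A$ and $B$ be the count vectors of the true samples of $X$ and $Y$.

An integer vector of dimension $2m$ and expected $\ell_1$-norm at most $\epsilon m$ has entropy $O(\epsilon m\ln(1/\epsilon))$ for small $\epsilon$. Since $\psi$ is fixed,

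$$H(B\mid A)\le H(A-g)+H(B-\psi(g))=O(p^{3/2}m\ln(1/p))\le\alpha^6t.$$

Take $l/t$ copies of $(A,B)$ that, given $Z$, are independent of each other and of $(V,W)$. For the resulting tuples $\mathbf A$ and $\mathbf B$,

$$I(V;\mathbf B\mid W)\le I(V;\mathbf A\mid W)+H(\mathbf B\mid\mathbf A).$$

The order of the samples carries no information beyond their counts, so the claim follows. ∎

### B.3 An approximate isometry

**Claim 12.** *There are a random variable $W$ with $I(Z;W)\le2\alpha m$, and an orthogonal matrix $U$ determined by $W$, such that $\mathbb E|Y-UX|^2=O(\tau m)$.*

*Proof.* Let $W_{i,k}$ consist of $i$ samples of $X$ and $k$ samples of $Y$. Let $\mathsf A(i,k)$ be the mutual information of two new samples of $X$ given $W_{i,k}$. Define $\mathsf B(i,k)$ likewise for two samples of $Y$, and $\mathsf C(i,k)$ for one sample of each.

Put $m_1=\lceil\alpha m\rceil$ and $m_2=\lceil\alpha^3m\rceil$, and let $m_3\in[\alpha^5m,2\alpha^5m]$ be a multiple of $t$. Independently choose integers

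- $i\in[0,m_1)$ with probability $(m_1-1-i)/\binom{m_1}2$,
- $k\in[0,m_2)$ uniformly, and
- $u,u'\in[0,m_3)$ uniformly.

Put $k'=k+u+u'$ and $W=(i,k',W_{i,k'})$. Each sample carries at most $\ln2$ of information about $Z$, so $I(Z;W)\le2\alpha m$.

*Comparing $\mathsf B$ with $\mathsf C$.* Apply Claim 11 given $W_{i,k}$, with $l=m_3$ and with $V$ consisting of $m_3$ further samples of $Y$. Expanding both sides by the chain rule gives

$$\mathbb E\,\mathsf B(i,k')\le\mathbb E\,\mathsf C(i+u,k+u')+\alpha^6/m_3.$$

The function $F(i,k)=I(Z;W_{i,k})$ is 1-Lipschitz in each argument, and

$$\mathsf C(i,k)=F(i+1,k)+F(i,k+1)-F(i,k)-F(i+1,k+1).$$

So the sum of $\mathsf C$ over a rectangle telescopes to four values of $F$. Shifting the rectangle by $(-u,u)$ changes this sum by at most $8m_3$. An expectation over $(i,k)$ is the total of $m_1-1$ rectangle sums, divided by $\binom{m_1}2m_2$. The shift therefore changes it by at most $16m_3/(m_1m_2)$, and

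$$\mathbb E\,\mathsf B(i,k')\le\mathbb E\,\mathsf C(i,k')+O(\alpha/m).\tag{4}$$

*Bounding $\mathsf A$.* Let $\xi_1,\dots,\xi_{m_1}$ be samples of $X$, and let $\mathcal D$ be their joint divergence from the uniform law. For fixed $k'$, the chain rule gives

$$\sum_i(m_1-1-i)\mathsf A(i,k')=\sum_lI(\xi_l;\xi_{<l}\mid W_{0,k'})\le\mathcal D+k'.$$

To bound $\mathcal D$, condition on the sampled coordinates, and let $S$ be their set. Let $P$ be the law of the signs, and let $\hat P$ be the law they would have if $X$ were uniform on $\{\pm1\}^m$. The function $\ln\hat P$ is a sum of one term per coordinate in $S$, and the expectation of each term is the same for both values of that bit. Hence

$$\mathrm{KL}(P\|\mathrm{unif})=\mathrm{KL}(\hat P\|\mathrm{unif})+\mathrm{KL}(P\|\hat P).$$

In the first term, a coordinate drawn once contributes $0$. A coordinate drawn twice contributes $(1+O(\rho))\rho^4/2$, and one drawn $l\ge3$ times contributes at most $l$. So this term has expectation at most $(1+O(\rho))\binom{m_1}2\rho^4/(2m)+O(\alpha^3m)$.

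The second term is at most the divergence from uniform of the bits of $X$ in $S$. By (R1) and (E2), this is at most $\eta m+n\ln2$, plus $b$ for each block that contains more than $\frac12\log_2M$ elements of $S$. The expected number of draws in a block is at most $2\alpha b\le\frac14\log_2M$. By Chebyshev's inequality, a block is exceptional with probability $o(1)$. So the second term has expectation at most $\eta m+o(m)$.

Since $k'=O(\alpha^3m)$, we conclude that

$$\mathbb E\,\mathsf A(i,k')\le(1+O(\rho))\frac{\rho^4}{2m}.\tag{5}$$

*Passing to covariances.* Given $W$, let $\mu_X,\mu_Y$ be the conditional means, and let $\Sigma_{XX},\Sigma_{YY},\Sigma_{XY}$ be the conditional covariance matrices. Let $\mathsf a,\mathsf b,\mathsf c$ be the expected squared Frobenius norms of these three matrices, each divided by $m$.

If two bits have means $\mu,\mu'$ and covariance $\kappa$, then their sampled signs $\xi,\xi'$ have the law

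$$\tfrac14\big((1+\rho\mu\xi)(1+\rho\mu'\xi')+\rho^2\kappa\xi\xi'\big).$$

Their mutual information is $(1+O(\rho))\rho^4\kappa^2/2$. Averaging over the two coordinates, (5) and (4) become

$$\mathsf a\le1+O(\rho),\qquad\mathsf b\le(1+O(\rho))\mathsf c+O(\rho).\tag{6}$$

By (E1), $|\mathbb E[Y_v\mid W]|^2\le b(\rho+\max_y\Pr[Y_v=y\mid W])$. Apply Fact 10, letting each list consist of a most likely value. This gives $\mathbb E|\mu_Y|^2=O(\rho m)$, and likewise $\mathbb E|\mu_X|^2=O(\rho m)$. The diagonal of $\Sigma_{YY}$ then shows that $\mathsf b\ge1-O(\rho)$.

Given $W$, let $\bar X$ be the matrix with rows $\sqrt{\Pr[Z=z\mid W]}\,(X(z)-\mu_X)$, and put $K_X=\bar X\bar X^{\mathsf T}$. Define $\bar Y$ and $K_Y$ in the same way. Then

$$\mathbb E\|K_X-K_Y\|_F^2=(\mathsf a+\mathsf b-2\mathsf c)m.$$

In particular $2\mathsf c\le\mathsf a+\mathsf b$, which together with (6) shows that $\mathsf b,\mathsf c=O(1)$. Using (6) again,

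$$\mathsf a+\mathsf b-2\mathsf c\le1-\mathsf b+O(\rho)=O(\rho).$$

Choose an orthogonal $U$ that minimizes $\|\bar Y-\bar XU^{\mathsf T}\|_F$. The singular value decomposition, (P5), and the bound $\operatorname{rank}(K_X-K_Y)\le2m$ give

$$\begin{aligned}\|\bar Y-\bar XU^{\mathsf T}\|_F^2&=\operatorname{tr}K_X+\operatorname{tr}K_Y-2\|K_X^{1/2}K_Y^{1/2}\|_1\\&\le\|K_X^{1/2}-K_Y^{1/2}\|_F^2\le\sqrt{2m}\,\|K_X-K_Y\|_F.\end{aligned}$$

Taking expectations and restoring the means yields $\mathbb E|Y-UX|^2=O(\sqrt\rho\,m)=O(\tau m)$. ∎

### B.4 From the isometry to a map of blocks

Split $U$ into $b\times b$ blocks $U_{vu}$, and put $w_{vu}=\langle Y_v,U_{vu}X_u\rangle/b$. Call $v$ *typical* if

$$|Y_v-(UX)_v|^2\le b/4\qquad\text{and}\qquad\sum_u|U_{vu}X_u|^2\le b/\tau.$$

Orthogonality gives $\sum_{v,u}|U_{vu}X_u|^2=m$. Together with Claim 12, this shows that the expected number of atypical indices is $O(\tau n)$. A typical $v$ satisfies $\sum_uw_{vu}\ge1/2$. Call it *diffuse* if $|w_{vu}|\le\tau$ for all $u$.

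*Few indices are diffuse.* Let $\mathcal R\subseteq[n]$ contain each index independently with probability $\tau$. Put $z_v=\sum_{u\in\mathcal R}U_{vu}X_u$. Fix $Z$, $W$ and a diffuse $v$. Then $\mathbb E_{\mathcal R}|z_v|^2\le2b$.

The variable $\Xi=\langle Y_v,z_v\rangle/b$ has mean at least $\tau/2$. It is a sum of independent terms, each with range at most $\tau$. So its fourth central moment is at most $3(\operatorname{Var}\Xi)^2+\tau^2\operatorname{Var}\Xi$, and therefore $\mathbb E\,\Xi^4\le24(\mathbb E\,\Xi^2)^2$. By the Paley–Zygmund inequality, $|\Xi|\ge\tau/4$ with probability at least $1/50$. With probability at least $1/100$ we also have $|z_v|^2\le200b$, and then

$$|\langle Y_v,z_v\rangle|\ge\frac\tau{60}\sqrt b\,|z_v|>0.$$

In that case Fact 8 puts $Y_v$ in a list of $O(1/\tau^2)$ codewords determined by $V=(W,\mathcal R,X_{\mathcal R})$. We have $I(Z;V)\le2\alpha m+\tau n\ln M$. By Fact 10, the expected number of diffuse indices is $O(\tau n)$.

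*Most other indices copy a block of $X$.* Let $\mathcal N(v)=\{u:\|U_{vu}\|\ge\tau\}$. Since $\sum_u\|U_{vu}\|_F^2=b$, we have $|\mathcal N(v)|\le b/\tau^2$. A typical $v$ that is not diffuse has some $u\in\mathcal N(v)$ with $|w_{vu}|>\tau$. If $Y_v\ne X_u$, then Fact 9 puts $Y_v$ in a list of $O(b^3/\tau^4)\le b^4$ codewords determined by $W$. By Fact 10, this happens for $O(\tau n)$ indices in expectation.

Let $\mathcal E$ be the event that all but at most $\delta n$ indices $v$ satisfy $Y_v=X_u$ for some $u\in\mathcal N(v)$. For small $\tau$, Markov's inequality gives $\Pr[\mathcal E]\ge1/2$.

Since $I(Z;W)\le2\alpha m$, (P3) shows that $\mathcal E$ has probability at least $\frac14e^{-4\alpha m}$ when $Z$ and $W$ are drawn independently. Fix a value of $W$ that attains this bound. There are at most $(b/\tau^2)^n=e^{o(m)}$ ways to choose $\pi(v)\in\mathcal N(v)$ for all $v$, where we set $\pi(v)=1$ if $\mathcal N(v)$ is empty. One of these maps satisfies the conclusion of Lemma 6 with probability at least $e^{-5\alpha m}\ge M^{-\gamma n/2}$. ∎

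## C Lower Bounds under Weaker Assumptions and for Related Problems

Seymour's exact reduction from disjoint paths to the Hadwiger number is described in [9]. Lemma 7 provides a reduction that also preserves approximation.

*Proof of Theorem 2.* Take an instance of Maximum Node-Disjoint Paths on $n$ vertices, with demand pairs $(s_i,t_i)$ and optimum OPT. Attach a pendant left terminal to $s_i$ and a pendant right terminal to $t_i$. Label both by the $i$-th word of a code in $\{\pm1\}^d$ of distance greater than $d/4$, where $d=\Theta(\log n)$. Then $\operatorname{val}_0=\operatorname{val}_{d/4}=\mathrm{OPT}$, and the pairs counted in a rooted model give disjoint paths.

Apply Lemma 7 with $j=0$ and $\zeta=1/4$, which takes polynomial time. The proof of its upper bound is constructive. From a clique minor of order at least $h(G)/\alpha$, it finds a copy whose rooted model routes $\Omega(\mathrm{OPT}/(\alpha^2d))-O(1)$ pairs. Returning the better of this routing and a single path gives an $O(\alpha^2\log n)$-approximation.

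Chuzhoy, Kim and Nimavat [4] proved that Node-Disjoint Paths has no $2^{O(\log^{1-\varepsilon}n)}$-approximation under the first assumption of Theorem 2. Under the second, they proved that it is hard to approximate within $n^{\Omega(1/(\log\log n)^2)}$. Both statements follow. ∎

Let $\nabla(G)$ be the maximum of $|E(H)|/|V(H)|$ over all minors $H$ of $G$. Let $\nabla_r(G)$ be the same maximum over minors whose branch sets have radius at most $r$.

**Corollary 13.** *Unless Almost ETH fails, there is $\varepsilon>0$ such that none of the following has a polynomial-time $n^\varepsilon$-approximation: $\nabla(G)$, $\nabla_r(G)$ for any fixed $r\ge2$, and the largest minimum degree of a minor of $G$.*

*Proof.* Use the graph from Theorem 1. In the satisfiable case, every vertex used by the rooted model of Lemma 5 is within distance two of its terminal inside its own set. So the dense minor in Lemma 7 shows that $\nabla_2(G)=\Omega(\sqrt{B\Lambda})$. In the unsatisfiable case, (P6) gives $\nabla(G)=O(\sqrt d\,2^{-\zeta d/2}\sqrt{B\Lambda})$. All the listed parameters lie between $\nabla_2(G)$ and $2\nabla(G)$. ∎
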